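\documentclass[reqno,12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,mathrsfs}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cU{\mathcal U}\def\cX{\mathcal X}
\def\bG{\mathbf G}\def\vep{\varepsilon}\def\hh{\check h}\def\MM{\check M}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Arnold diffusion for every non-degenerate Gevrey perturbation]{Arnold diffusion for every non-degenerate Gevrey perturbation of a generic integrable Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

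\begin{abstract}
Genericity theorems on Arnold diffusion in \emph{a priori} stable systems take the perturbation from a residual set which has no explicit description. We show that this genericity can be moved entirely to the integrable part. For a residual set of smooth convex Hamiltonians $H_0(p)$, \emph{every} analytic or Gevrey perturbation $H_1(q,p,t)$ satisfying two explicit open conditions produces Arnold diffusion along a resonance of $H_0+\vep H_1$, for \emph{every} small $\vep>0$. The residual set does not depend on $H_1$, and the number of degrees of freedom is $n+\frac12$ with any $n\ge2$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\T=\R/\Z$ and $n\geq2$. On the phase space $\T^n\times\R^n$ we study the equations
\begin{equation}\label{ham}
\dot q=\partial_pH,\qquad \dot p=-\partial_qH,\qquad H=H_0(p)+\vep H_1(q,p,t),\quad t\in\T .
\end{equation}
One speaks of Arnold diffusion when the action $p$ of some orbit changes by an amount which does not tend to zero with $\vep$. Arnold \cite{Ar} gave the first example and expected the phenomenon to be general.

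In the \emph{a priori} unstable case the unperturbed system already contains a pendulum. Smooth genericity of diffusion was proved there in \cite{CY1,CY2,DLS,Tr}; see also \cite{Be}. Chen and Cheng \cite{CC} obtained Gevrey genericity, and analytic results were proved in \cite{CL,DZ} and, for \emph{a priori} chaotic maps, in \cite{GT}. The system \eqref{ham} is called \emph{a priori} stable. Following Mather's announcement \cite{Ma2}, diffusion for generic smooth perturbations of a convex $H_0$ was established in \cite{BKZ,Ch,CX,KZ}. A recent preprint of Gulkanov \cite{Gu} treats generic analytic perturbations of generic autonomous integrable systems.

None of these \emph{a priori} stable theorems can be applied to a \emph{given} perturbation. Each needs a transversality property of homoclinic orbits whose splitting is smaller than every power of $\vep$. This property is obtained by discarding a set of perturbations which is known to be small, but is otherwise unknown. The purpose of this paper is to prove that, for a generic integrable part, no Gevrey perturbation has to be discarded for this reason.

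\begin{Def}[\emph{Gevrey perturbation}]
Fix $R>0$, and let $B_R=\{|p|<R\}$. For an integer $s\geq1$, let $\bG_s$ be the set of smooth functions $G(q,p,t)$ on $\T^n\times\R^n\times\T$ which vanish for $p\notin B_R$ and satisfy
$|\partial^kG|\leq s^{|k|+1}(k!)^s$ for all multi-indices $k$. Put $\bG=\bigcup_s\bG_s$.
\end{Def}

Every analytic function, and every Gevrey function of any exponent and width, belongs to $\bG$ after multiplication by a Gevrey cut-off in $p$. Our orbits stay near a compact arc in $B_R$, so such a cut-off does not affect the results.

\subsection{Setup and main result}
Fix a smooth function $H_*$ on $\R^n$ whose Hessian is bounded and uniformly positive definite. Let $\cH$ be the set of smooth functions $H_0(p)$ with positive definite Hessian which equal $H_*$ outside $B_R$. With the $C^\infty$ topology it is a Baire space.

Write $q=(x,y)\in\T^{n-1}\times\T$ and $p=(p_x,p_y)$. We consider the resonance
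$$\Sigma=\{p\in B_R:\ \partial_{p_x}H_0(p)=0\},$$
a smooth curve parameterized by the frequency $\omega(p)=\partial_{p_y}H_0(p)$. For $p\in\Sigma$ put
$$V(q,t)=H_1(q,p,t),\qquad Z(x)=\int_{\T^2}V(x,y,t)\,dy\,dt .$$
We call $x\in\T^{n-1}$ \emph{observable} if there is a line $\ell(t)=(x,y_0+\omega(p)t,t)$ along which the linear system
\begin{equation}\label{obs}
\Big(\eta+\int_0^t\partial_q^2V(\ell(s))\,\xi\,ds\Big)\wedge\partial_qV(\ell(t))=0\qquad\text{for all }t\in\R
\end{equation}
has no solution $(\xi,\eta)\in\R^n\times\R^n$ other than zero. Our assumptions at $p$ are the following.
\begin{enumerate}
\item[\bf(H1)] $Z$ attains its maximum at a single point $x_*$, and this maximum is non-degenerate.
\item[\bf(H2)] The point $x_*$ is observable. If $n=2$, it suffices that some point be observable.
\end{enumerate}
Hypothesis (H1) is the usual one. Observability means that a Gram determinant, computed from $V$ on a bounded segment, is not zero. Both conditions are therefore open in $p$ and $C^2$-open in $H_1$, and neither involves $\vep$. Some condition like (H2) is necessary, because $p_y$ is conserved when $H_1$ does not depend on $y$. Let $\Sigma(H_1)$ be the relatively open set of those $p\in\Sigma$ at which (H1) and (H2) hold.

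\begin{The}\label{main}
There is a residual set $\cR\subset\cH$ with the following property. Let $H_0\in\cR$, and let $H_1\in\bG$ be arbitrary. Then there is a locally finite subset $\cP$ of $\Sigma(H_1)$, consisting of points with rational frequency, such that for each compact arc $\Gamma\subset\Sigma(H_1)\setminus\cP$ there are $\vep_0,C>0$ for which the following holds.

For every $\vep\in(0,\vep_0)$ and all $c_1,\dots,c_k\in\Gamma$, the system \eqref{ham} has an orbit and times $t_1<\dots<t_k$ with
$$|p(t_i)-c_i|\leq C\sqrt\vep\quad(1\le i\le k),\qquad \dist(p(t),\Gamma)\leq C\sqrt\vep\quad(t_1\leq t\leq t_k).$$
In particular, if {\rm(H1)} and {\rm(H2)} hold at one point, then there is a drift of size independent of $\vep$ for all small $\vep$.
\end{The}

For analytic potentials, (H2) can be read off the Fourier series.

\begin{The}\label{main2}
Let $V(q,t)$ be a real analytic potential satisfying {\rm(H1)}, and put $F(y,t)=\partial_qV(x_*,y,t)$. Assume that $F$ is not everywhere parallel to one fixed vector, and that the Fourier support of $\partial_yF$ spans $\R^2$. Then {\rm(H2)} holds at all but finitely many points of $\Sigma$. Hence, for $H_0\in\cR$, the conclusion of Theorem \ref{main} holds for $H_0+\vep V$ along every compact arc which avoids a certain closed countable subset of $\Sigma$.
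\end{The}

An example is
$V=\sum_{i=1}^n\cos2\pi q_i+\cos2\pi(q_1+\dots+q_n-t)$.

\begin{Rem}
The closest earlier result is that of Bernard, Kaloshin and Zhang \cite{BKZ}. They obtain diffusion along the same kind of arcs for a given $H_0$, and for an unspecified open and dense subset of a cusp-shaped set of perturbations. The point of Theorem \ref{main} is the order of the quantifiers. One set $\cR$ serves for all $H_1$ and all $\vep$, and it is not obtained by intersecting residual sets attached to individual perturbations.
\end{Rem}

\begin{Rem}[What is not proved]
The orbits do not cross the double resonances in $\cP$. The threshold $\vep_0$ depends on $H_1$, so we do not settle whether a uniform drift is dense in a full neighborhood of $H_0$. The integrable part is smooth and generic, and nothing is claimed for a prescribed one such as $|p|^2/2$.
\end{Rem}

\subsection{Outline of this paper}
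In \cite{CC} the unperturbed Hamiltonian is allowed to be less regular than the perturbation. We turn this difference into the source of transversality. At precision $\delta$, a Gevrey ball has only $\exp(|\log\delta|^C)$ distinguishable elements. A continuum of minimal heteroclinic orbits, on the other hand, imposes on $H_0$ more independent conditions than any power of $|\log\delta|$. A random $H_0$ therefore excludes such continua for all perturbations at once.

This counting descends from the dimension argument of Cheng and Yan \cite{CY1}, which treats all invariant circles of one system. It is also related to the work of Bernard and Contreras \cite{BC}, which treats all cohomology classes. The entropy bound is classical \cite{KT}, and the probabilistic step is a variant of the isolation lemma of \cite{MVV}. The construction of orbits uses Bernard's pseudographs \cite{Be}, and the analysis of the resonance follows the ideas of \cite{BKZ}.

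Since the perturbation is arbitrary, we cannot assume that the number of Aubry classes is finite, and we have no modulus of continuity for weak KAM solutions as functions of $H_1$. Theorem \ref{force} and Lemma \ref{anchor} remove the need for these two properties.

Section \ref{s2} recalls Mather theory, and Section \ref{s3} introduces the relevant heteroclinic orbits. In Section \ref{s4} we show that their total disconnectedness gives diffusion. Section \ref{s5} contains the entropy and isolation estimates. The theorems are proved in Section \ref{s6}.

\section{Preliminaries: Mather theory}\label{s2}
Let $H$ be as in \eqref{ham}, with $\vep$ so small that $\partial^2_pH$ is uniformly positive definite, and let $L$ be its Lagrangian. The \emph{momentum} of a piecewise $C^1$ curve is $p(t)=\partial_vL(\gamma(t),\dot\gamma(t),t)$. Let $M=\T^n$ and $\MM=(\R/2\Z)\times\T^{n-1}$. Denote by $\pi:\MM\to M$ the double covering and by $\tau$ its deck involution. For $c\in\R^n$ put
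$$A_c(\gamma)=\int\big(L(\gamma,\dot\gamma,t)-c\cdot\dot\gamma+\alpha(c)\big)\,dt,$$
where $\alpha$ is Mather's function. Let $h_c^k(q,q')$ be the least action of a curve $[0,k]\to M$ from $q$ to $q'$. The Peierls barrier is $h=\liminf_kh^k_c$, and the time-zero Aubry set is $\cA=\{a:h(a,a)=0\}$. On $\MM$ we write $\hh^k_c$ and $\hh$.

A \emph{weak KAM solution} is a continuous function $u$ on $M\times\T$ whose increment along any curve is at most the action, and such that each point is the end of a backward infinite curve along which equality holds. Curves giving equality are called \emph{calibrated}. We abbreviate $u(q,0)$ to $u(q)$. Let $I(u)$ be the set of points $\gamma(0)$, where $\gamma$ is calibrated on all of $\R$. The following standard facts hold on $M$ and on $\MM$; see \cite{Ma1,Be,CIS}.

\begin{enumerate}
\item[(M1)] The functions $h^k_c$ are uniformly bounded, equi-Lipschitz and uniformly semiconcave, and each is continuous in $c$. Thus $\min_{k_1\leq k\leq k_2}h^k_c\to h$ uniformly as $k_2\to\infty$ and then $k_1\to\infty$. If $u$ is continuous on a compact set $S$, then $\min_{z\in S}[u(z)+h(z,\cdot)]$ is a weak KAM solution.
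\item[(M2)] Weak KAM solutions are Lipschitz and satisfy $\partial_tu+H(q,c+\partial_qu,t)=\alpha(c)$ almost everywhere. If $(H,c)$ converges, with $H$ converging in $C^2$, then normalized solutions subconverge to a solution, and calibrated curves to calibrated curves.
\item[(M3)] The barrier satisfies the triangle inequality, and every weak KAM solution satisfies $u(q')-u(q)\leq h(q,q')$. Moreover
$$h(q,q')=\min_{a\in\cA}[h(q,a)+h(a,q')],\qquad u(q)=\min_{a\in\cA}[u(a)+h(a,q)].$$
The Aubry set of $\MM$ is $\pi^{-1}\cA$, and $h(\pi q,\pi q')=\min\{\hh(q,q'),\hh(q,\tau q')\}$.
\item[(M4)] The set $I(u)$ is compact and contains $\cA$. Each $q\in I(u)$ lies on a unique calibrated orbit $\gamma_q$, which contains every calibrated curve starting or ending at $(q,0)$. The map $\phi(q)=\gamma_q(1)$ is a homeomorphism of $I(u)$. Any backward limit point $a$ and forward limit point $b$ of $q$ belong to $\cA$, and
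$$u(q)=u(a)+h(a,q),\qquad u(b)=u(q)+h(q,b).$$
Conversely, if the last equality holds for some $b\in\cA$, then $q\in I(u)$.
\end{enumerate}

\begin{Lem}\label{lip}
Let $C$ denote constants depending only on the convexity of $H_0$ and on $C^2$ bounds for $H_0-H_*$ and $H_1$. A minimizer of $A_c$ of duration at least $2\vep^{-1/2}$ satisfies $|p(t)-c|\leq C\sqrt\vep$, and the corresponding function $h^k_c$ is $C\sqrt\vep$-Lipschitz. Weak KAM solutions are $C\sqrt\vep$-semiconcave and $C\sqrt\vep$-Lipschitz in $q$. Orbits $\gamma,\gamma'$ of $I(u)$ satisfy
\begin{gather}
|u(\gamma(t)+\xi,t)-u(\gamma(t),t)-(p(t)-c)\cdot\xi|\leq C\sqrt\vep\,|\xi|^2,\label{sand}\\
|p(t)-p'(t)|\leq C\sqrt\vep\,\dist(\gamma(t),\gamma'(t)).\label{graph}
\end{gather}
\end{Lem}
\begin{proof}
We have $|\partial_v^2L|\leq C$ and $|\partial_q\partial_vL|+|\partial_q^2L|\leq C\vep$. Add to a minimizer a displacement which grows linearly from $0$ to $\xi$ on $[t-\vep^{-1/2},t]$. The action up to time $t$ changes by $(p(t)-c)\cdot\xi+O(\sqrt\vep|\xi|^2)$. So the least action is $C\sqrt\vep$-semiconcave in the endpoint, with supergradient $p(t)-c$. Being periodic, it is $C\sqrt\vep$-Lipschitz. The same argument applies to the initial point and to weak KAM solutions. Using it on both sides of $t$ gives \eqref{sand}. Comparing the expansions \eqref{sand} at two points gives \eqref{graph}.
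\end{proof}

\section{Weak KAM solutions and heteroclinic orbits}\label{s3}
In this section and the next, $U\subset\T^{n-1}$ is an open ball of radius less than $1/4$, and $c$ is a class with the following property.
\begin{enumerate}
\item[\bf(R1)] For every weak KAM solution $u$ on $M$, all orbits of $I(u)$ stay in $U\times\T$.
\end{enumerate}
Let $U_0,U_1$ be the two components of $\pi^{-1}(U\times\T)$, and let $\cA_i=U_i\cap\pi^{-1}\cA$.

\begin{Lem}\label{sheet}
If $a,b\in\cA_i$, then $\hh(a,b)=h(\pi a,\pi b)<\hh(a,\tau b)$.
\end{Lem}
\begin{proof}
Take minimizers on $M$ from $\pi a$ to $\pi b$ whose durations tend to infinity and whose actions tend to $h(\pi a,\pi b)$. Every limit of integer translates of these curves is calibrated by $u=h(\pi a,\cdot)$. Such a limit is either defined on $\R$ or has an endpoint in $\cA$. In both cases it lies on an orbit of $I(u)$. By (R1), all but finitely many of the minimizers stay in $U\times\T$, so their lifts from $a$ end at $b$. Thus $\hh(a,\tau b)>h(\pi a,\pi b)$, and (M3) gives the equality.
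\end{proof}

Let $w$ be a weak KAM solution on $\MM$. An orbit of $I(w)$ is called \emph{crossing} if it leaves $U_0\cup U_1$ at some time. Let $\cX(w)\subset I(w)$ be the set of initial points of crossing orbits.

\begin{Lem}\label{cross}
A crossing orbit is backward asymptotic to one of $\cA_0,\cA_1$ and forward asymptotic to the other. The set $\cX(w)$ is open in $I(w)$.
\end{Lem}
\begin{proof}
Limit sets of the flow are connected, so each end of the orbit $\gamma$ is asymptotic to a single $\cA_i$. Suppose that a backward limit point $a$ and a forward limit point $b$ lie in the same $\cA_i$. For $q=\gamma(k)$, $k\in\Z$, Lemma \ref{sheet} gives
$$\hh(a,q)+\hh(q,b)=w(b)-w(a)\leq h(\pi a,\pi b)\leq h(\pi a,\pi q)+h(\pi q,\pi b).$$
Since $h\leq\hh$, we get $h(\pi a,\pi q)=\hh(a,q)=w(q)-w(a)$. So $\pi\gamma$ is calibrated by $h(\pi a,\cdot)$, and it is not crossing by (R1). Finally, an orbit going from one sheet to the other leaves $\bar U_0\cup\bar U_1$, which is an open condition.
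\end{proof}

\section{Variational mechanism of diffusing orbits}\label{s4}
For a semiconcave function $u$ on $M$, let $\cG(c,u)$ be the set of points $(q,c+du(q))$ at which $du(q)$ exists. In what follows, a \emph{continuum} is a compact connected set with more than one point. The next theorem is a form of Arnold's mechanism as treated in \cite{Be}, with no assumption on the Aubry classes.

\begin{The}\label{force}
Assume {\rm(R1)}, and assume that no set $\cX(w)$ contains a continuum. Then $c$ has a neighborhood with the following property. For all $c',c''$ in it and every semiconcave $u'$, there is a semiconcave $C\sqrt\vep$-Lipschitz function $u''$ such that each point of $\cG(c'',u'')$ is the end of an orbit segment of positive integer duration starting on $\cG(c',u')$. Along this segment $\dist(p,\{c',c''\})\leq C\sqrt\vep$.
\end{The}
\begin{proof}
Fix a weak KAM solution $u$ of class $c$ on $M$, and regard it also as a function on $\MM$. Put
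$$w(q)=\min_{a\in\cA_0}[u(a)+\hh(a,q)].$$
By (M3), $u=\min(w,w\circ\tau)$. Also $w=u$ on $\cA_0$.

\textbf{Step 1: the initial region.} By Lemma \ref{sheet}, $w\circ\tau>u$ on $\cA_0$. The same holds on the compact set $I_0=U_0\cap\pi^{-1}I(u)$. Indeed, $w\circ\tau-u$ does not increase along curves calibrated by $u$, and the orbits of $I_0$ accumulate on $\cA_0$. So $I_0$ has a compact neighborhood $N\subset U_0$ on which $w=u$. Consequently $w=\min_{z\in N}[u(z)+\hh(z,\cdot)]$.

For $a\in\cA_1$ and $a'\in\cA_0$, Lemma \ref{sheet} gives
\begin{equation}\label{noreturn}
w(a)+\hh(a,a')>u(a)+h(\pi a,\pi a')\geq w(a').
\end{equation}
By (M4), all crossing orbits of $w$ therefore go from $\cA_0$ to $\cA_1$. Moreover,
\begin{equation}\label{strict}
w(a)+\hh(a,q)>w(q)\qquad\text{for }a\in\cA_1,\ q\in\cX(w).
\end{equation}
Otherwise the solution $w(a)+\hh(a,\cdot)\geq w$ would equal $w$ along its backward calibrated curve ending at $q$. That curve would be $\gamma_q$, and its backward limit points would violate \eqref{noreturn}.

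\textbf{Step 2: the intermediate region.} Let $K\subset\cX(w)$ be the compact set of points whose orbit is outside $U_0\cup U_1$ at some time in $[0,1]$. We claim that for each $b\in\cA_1$ there is $q\in K$ with
\begin{equation}\label{lead}
w(\phi^mq)+\hh(\phi^mq,b)=w(b)\qquad\text{for all }m.
\end{equation}
Choose $a\in\cA_0$ with $w(b)=w(a)+\hh(a,b)$, and take long minimizers from $a$ to $b$ whose actions tend to $\hh(a,b)$. Translate each by an integer so that it is outside $U_0\cup U_1$ at some time in $[0,1]$. Any limit is calibrated by $w$. It is defined on $\R$, since by (M4) it would otherwise be part of an Aubry orbit. The remaining parts of the minimizers give \eqref{lead}.

By Lemma \ref{sheet}, the set
$$W=\{q:\ \hh(q,b)<\hh(q,\tau b)\text{ for all }b\in\cA_1\}$$
is an open neighborhood of $\cA_1$. The space $\cX(w)$ is locally compact and contains no continuum, so it has a basis of compact open sets. Cover $K$ by finitely many such sets, each of which is mapped into $W$ by some iterate of $\phi$. Let $K'$ be the union of these images. It is compact, totally disconnected and open in $I(w)$. Hence there is an open set $O\supset K'$ with
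$$\bar O\subset W,\qquad \bar O\cap I(w)=K',$$
which is a finite union of sets of small diameter with disjoint closures. Every constant $1$-form is exact near $\bar O$.

\textbf{Step 3: minimizers are interior.} For $e\in M$ consider
$$\Phi_e(z,q)=u(z)+\hh(z,q)+h(\pi q,e),\qquad (z,q)\in N\times\bar O.$$
Since $\bar O\subset W$, we have $h(\pi q,e)=\min_{b\in\cA_1}[\hh(q,b)+h(\pi b,e)]$. Therefore
$$\Phi_e(z,q)\geq w(q)+h(\pi q,e)\geq\min_{b\in\cA_1}[w(b)+h(\pi b,e)].$$
By \eqref{lead} this lower bound is attained. Let $(z,q)$ attain it. Then $w(q)+\hh(q,b)=w(b)$ for some $b\in\cA_1$, so $q\in I(w)\cap\bar O=K'\subset O$. Also $w(z)+\hh(z,q)=w(q)$. By (M3) there is $a\in\cA_0\cup\cA_1$ with
$$w(z)+\hh(z,a)=w(a),\qquad w(a)+\hh(a,q)=w(q).$$
By \eqref{strict}, $a\in\cA_0$. Hence $u(z)+h(\pi z,\pi a)=u(a)$, and so $z\in I_0\subset\operatorname{int}N$. By compactness, on the boundary of $N\times\bar O$ the function $\Phi_e$ exceeds its minimum by a positive amount independent of $e$.

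\textbf{Step 4: change of class.} Let $\tilde u$ be semiconcave and uniformly close to $u$, and let $c',c''$ be close to $c$. Near $\bar O$ choose $f$ with $df=c'-c''$ and $|f|=O(|c'-c''|)$. Define
$$u''(e)=\min\big[\tilde u(z)+\hh_{c'}^{k}(z,q)+f(q)+h_{c''}^{k'}(\pi q,e)\big],$$
where $(z,q)\in N\times\bar O$ and $k,k'\in[k_1,k_2]$. By (M1) and Step 3, we can fix $k_2>k_1\geq2\vep^{-1/2}$ so that all minimum points are interior, once $(\tilde u,c',c'')$ is close enough to $(u,c,c)$. The first variation in $q$ shows that the two minimizing arcs have the same momentum at the junction. So they project to a single orbit. The first variation in $z$ shows that this orbit starts on $\cG(c',\tilde u)$. If $du''(e)$ exists, the orbit ends with momentum $c''+du''(e)$.

Finitely many solutions $u$ suffice, by compactness. If $c'$ is close to $c$, then by (M1) and (M2) every $u'$ gives a function
$$\tilde u=\min_{k_3\leq k\leq k_4}\min_z\,[u'(z)+h_{c'}^k(z,\cdot)],\qquad k_4>k_3\ge2\vep^{-1/2},$$
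to which, up to a constant, the construction applies for one of them. Each point of $\cG(c',\tilde u)$ is reached from $\cG(c',u')$ along a minimizer. The estimates follow from Lemma \ref{lip}.
\end{proof}

\section{Technical estimates on Gevrey functions}\label{s5}
\begin{Lem}[Entropy]\label{entropy}
For small $\eta>0$, every subset of $\bG_s$ contains an $\eta$-net for the $C^1$ norm with at most $\exp(|\log\eta|^{C_s})$ elements.
\end{Lem}
\begin{proof}
Extend the functions periodically in $p$. Integration by parts bounds the $k$-th Fourier coefficient by $C\exp(-|k|^{1/s}/C)$. So it suffices to prescribe the coefficients with $|k|\leq C|\log\eta|^s$, each with precision $\eta^2$.
\end{proof}

For an integer $m$ put
$$\rho=\rho_m=2^{-m},\qquad\lambda=\lambda_m=2^{-m^2},\qquad N=N_m=\lceil\rho^{-1/2}\rceil.$$
Let $J_m$ be the set of $j\in\Z^n$ such that $\rho(j+[-4,4]^n)\subset B_R$. In connection with this grid, distances between momenta are measured in the maximum norm.

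\begin{Def}\label{fan}
An \emph{$m$-fan} of a Hamiltonian with Lagrangian $L$ consists of $c\in\R^n$ and $\beta\in\R$ with $|c|,|\beta|\leq m$, indices $j_1,\dots,j_N\in J_m$, and piecewise $C^1$ curves $\sigma_i:[0,T_i]\to\MM$, $0\leq i\leq N$, with the following properties.
\begin{enumerate}
\item The curves have the same endpoints, speed at most $m$, and integer durations $T_i\leq\lambda^{-4}$.
\item The action $\int(L-c\cdot\dot\sigma_i+\beta)\,dt$ exceeds by less than $\lambda^2$ the least action of all curves with these endpoints and integer duration at most $\lambda^{-4}$.
\item For $i\geq1$, the momentum of $\sigma_i$ is at distance less than $\rho$ from $\rho j_i$ during a closed time interval of length $\rho^2$.
\item For $k>i\ge0$, the momentum of $\sigma_i$ stays at distance greater than $6\rho$ from $\rho j_k$.
\end{enumerate}
\end{Def}

Fix a smooth $\chi:\R^n\to[0,1]$ which is supported in $(-4,4)^n$ and equals $1$ on $[-3,3]^n$. Let $\theta_{m,j}$ be independent and uniformly distributed in $[0,1]$, and put
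$$H_0^\theta(p)=H_0(p)+\sum_{m\geq m_0}\lambda_m\sum_{j\in J_m}\theta_{m,j}\,\chi(p/\rho_m-j).$$
As $m_0\to\infty$, we have $H_0^\theta\to H_0$ in $C^\infty$, uniformly in $\theta$.

\begin{Pro}[Isolation]\label{isolate}
Let $H_0\in\cH$ satisfy $\partial_p^2H_0\geq3\nu>0$, and let $m_0$ be large. Then for almost every $\theta$ the following holds: for every $G\in\bG$ with $\|\partial_p^2G\|\leq\nu$, the Hamiltonian $H_0^\theta+G$ has an $m$-fan for only finitely many $m$.
\end{Pro}
\begin{proof}
For large $m_0$, all these Hamiltonians have Hessian at least $\nu$. Fix $s$, a large $m$, and indices $j_1,\dots,j_N$, which are distinct by (3) and (4). Let $E$ be the event that some admissible $G\in\bG_s$ gives an $m$-fan with these indices. It is an open set. Put $\theta_i=\theta_{m,j_i}$, and condition on all the other coefficients.

Replace $G$, $c$ and $\beta$ by elements of $\lambda^7$-nets, and locate the two endpoints in cubes of a grid of side $\lambda^7$. By Lemma \ref{entropy} there are at most $\exp(m^C)$ choices for these data. Fix one choice.

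Call a curve admissible if its endpoints are in the two cubes, its speed is at most $m$, and its duration is an integer at most $\lambda^{-4}$. Let $p^0(t)$ be its momentum for the chosen $G$ and $\theta_1=\dots=\theta_N=0$. Changing the $\theta_i$, or changing $G$ by $\lambda^7$ in $C^1$, moves the momentum by $O(\lambda/\rho)<\rho$. Let $\cK_i$ be the set of admissible curves such that
\begin{itemize}
\item $p^0$ stays at distance at least $5\rho$ from $\rho j_k$ for all $k>i$;
\item if $i\geq1$, then $p^0$ spends time at least $\rho^2$ within $2\rho$ of $\rho j_i$.
\end{itemize}
These sets do not depend on $\theta_1,\dots,\theta_N$. Let $\mu_i$ be the infimum over $\cK_i$ of the action for the chosen data.

By the Legendre transformation, the derivative of the action of a curve with respect to $\theta_k$ is
$$-\lambda\int\chi(p(t)/\rho-j_k)\,dt.$$
On $\cK_i$ it vanishes for $k>i$, and it is at most $-\lambda\rho^2$ for $k=i$. So $\mu_0$ is constant, $\mu_i$ depends only on $\theta_1,\dots,\theta_i$, and $\mu_i$ decreases in $\theta_i$ at rate at least $\lambda\rho^2$. Integrating successively in $\theta_N,\dots,\theta_1$ gives
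\begin{equation}\label{prob}
\mathbb P\big(|\mu_i-\mu_0|\leq3\lambda^2\text{ for all }i\big)\leq(6\lambda\rho^{-2})^N.
\end{equation}

Now suppose that a fan has data approximated by our choice. Then $\sigma_i\in\cK_i$. Passing between the exact and the chosen data, and correcting the endpoints, changes the action of an admissible curve by $O(m^2\lambda^3)<\lambda^2$. If $\mu$ is the least action in Definition \ref{fan}(2), it follows that $\mu-\lambda^2\leq\mu_i\leq\mu+2\lambda^2$ for all $i$. So the event in \eqref{prob} occurs.

Hence $\mathbb P(E)\leq\exp(m^C)(6\lambda\rho^{-2})^N$. Summing over the indices, the probability of an $m$-fan for some admissible $G\in\bG_s$ is at most
$$\exp(m^C)\,(C\lambda\rho^{-n-2})^N\leq\exp(m^C)\,2^{-2^{m/2}}.$$
This is summable in $m$. Apply the Borel--Cantelli lemma for each $s$.
\end{proof}

\section{Proof of the main results}\label{s6}
\subsection{Minimal orbits near the resonance}
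Let $P\subset\R^n$ be the compact set of all momenta of Aubry orbits of the class $c$, at all times. We call $c$ \emph{regular} for $H$, with respect to $U$, if the ball $|p-c|\le C\sqrt\vep$ of Lemma \ref{lip} lies in $B_R$, if (R1) holds, and if every weak KAM solution $w$ on $\MM$ has the next two properties.
\begin{enumerate}
\item[\bf(R2)] There are $C_1,\kappa>0$ as follows. Let $\gamma=(x,y)$ and $\gamma'=(x',y')$ be lifts to $\R^n$ of orbits of $I(w)$ which lie, for $t\geq0$, in the same component of the preimage of $U\times\T$. Put $d=|\gamma-\gamma'|$. Then for each $t_1\geq0$,
$$\text{either}\quad d(t_1)\leq C_1e^{-\kappa t_1}d(0),\quad\text{or}\quad 0<d(t)\leq2|y(t)-y'(t)|\ \text{ for all }t\geq t_1.$$
The same holds with time reversed.
\item[\bf(R3)] For every crossing orbit and every non-zero solution $(\xi,\eta)$ of the linearized Hamilton equations along it, there is a time $t$ with
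$$\dist(p(t),P)\geq3\vep,\qquad\eta(t)\wedge\dot p(t)\neq0.$$
\end{enumerate}

\begin{Pro}\label{regular}
Let $H_0\in\cH$, $H_1\in\bG$ and $c\in\Sigma(H_1)$. There are a ball $U$, a number $K$, and a closed neighborhood $\cU$ of $(H_0,H_1,c)$ in $\cH\times\bG\times B_R$ for the $C^2\times C^2\times\R^n$ topology, with the following property. Let $(H_0',H_1',c')\in\cU$ and $0<\vep\leq1/K$, and assume
\begin{equation}\label{nonres}
\partial_{p_x}H_0'(c')=0,\qquad|l_1\partial_{p_y}H_0'(c')+l_2|\geq K\sqrt\vep\quad\text{for }l\in\Z^2,\ 0<|l|\leq K.
\end{equation}
Then $c'$ is regular for $H_0'+\vep H_1'$.
\end{Pro}
\begin{proof}
Let $U$ be a ball about $x_*$ whose radius is small, depending on $(H_0,H_1,c)$ as specified in Step 3. Take any sequence $(H_0^i,H_1^i,c_i)\to(H_0,H_1,c)$ and $\vep_i\to0$ satisfying \eqref{nonres} with $K=i$. It suffices to show that $c_i$ is regular for large $i$. We argue by contradiction and pass to subsequences freely. Put $Q=\partial_p^2H_0(c)$ and $\omega_i=\partial_{p_y}H^i_0(c_i)$, and introduce
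$$s=\sqrt{\vep_i}\,t,\qquad \mathsf I=(p-c_i)/\sqrt{\vep_i}.$$
By Lemma \ref{lip}, along calibrated orbits $\mathsf I$ is bounded, and $x$, $y-\omega_it$ and $\mathsf I$ are equi-Lipschitz in $s$. For any curves with $x$ and $y-\omega_it$ equi-Lipschitz in $s$, and any continuous $f$,
\begin{equation}\label{av}
\int_{s_1}^{s_2}\Big(f(x,y,t)-\int_{\T^2}f(x,\cdot,\cdot)\Big)ds\longrightarrow0
\end{equation}
on intervals of bounded length. For a single harmonic in $(y,t)$, this follows by integration by parts from $|l_1\omega_i+l_2|/\sqrt{\vep_i}\to\infty$. The general case follows by approximation.

\textbf{Step 1: limits of solutions.} Let $w_i$ be normalized weak KAM solutions, all on $M$ or all on $\MM$, and let $v_i=w_i/\sqrt{\vep_i}$. The numbers $E_i=(\alpha(c_i)-H^i_0(c_i))/\vep_i$ are bounded by $\|H^i_1\|_{C^0}$. Almost everywhere,
\begin{equation}\label{HJ}
\partial_tv_i+\omega_i\partial_yv_i=\sqrt{\vep_i}\,\big(E_i-\tfrac12Q\partial_qv_i\cdot\partial_qv_i-V+o(1)\big).
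\end{equation}
So the $v_i$ are equi-Lipschitz, and we may assume $v_i\to v$ and $E_i\to E$. Taking Fourier coefficients in $(y,t)$ in \eqref{HJ} shows that $v$ depends only on $x$. By uniform semiconcavity, $\partial_qv_i\to\partial_qv$ almost everywhere. Averaging \eqref{HJ} over $(y,t)$ now gives
$$\tfrac12Q_{xx}\,dv\cdot dv+Z=E.$$
This holds almost everywhere, and hence, by semiconcavity, wherever $dv$ exists. It follows that $E\geq\max Z$. At a minimum of $v$ we have $dv=0$, so $E=\max Z$.

\textbf{Step 2: limits of orbits, and (R1).} Let $(x(s),\mathsf I(s))$ be a limit of orbits of $I(w_i)$. Passing to the limit in \eqref{sand} gives $\mathsf I=(dv(x),0)$. Since $dx/ds=Q_{xx}\mathsf I_x$, we get
$$\frac d{ds}v(x(s))=Q_{xx}\mathsf I_x\cdot \mathsf I_x=2\big(\max Z-Z(x(s))\big).$$
As $v$ is bounded, $x(s)$ converges at both ends to maximum points of $Z$. If these two points coincide, then $x(s)$ is constant and $\mathsf I=0$. On $M$ they always coincide. Applying this to all integer translates of the orbits gives (R1) for large $i$, and also
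\begin{equation}\label{Psmall}
\max_{p\in P}|p-c_i|=o(\sqrt{\vep_i}).
\end{equation}

\textbf{Step 3: proof of (R2).} The difference $z=(\Delta q,\Delta \mathsf I)$ of two orbits as in (R2) solves a linear equation in $s$. Its coefficients are bounded, being averages of the linearized vector field over the segments which join the orbits. By \eqref{av}, their integrals over intervals of length at most one are close to those of the constant system
$$\Delta q'=Q\,\Delta \mathsf I,\qquad\Delta \mathsf I_x'=-Z''(x_*)\Delta x,\qquad\Delta \mathsf I_y'=0,$$
provided $U$ is small and $i$ is large. The transition matrices over such intervals are therefore close as well.

The constant system has the invariant plane $E^c=\{\Delta x=0,\ (Q\Delta \mathsf I)_x=0\}$, on which it is nilpotent. On the quotient it reads $\Delta x''=-Q_{xx}Z''(x_*)\Delta x$, which is hyperbolic by (H1). So there is a splitting $E^s\oplus E^c\oplus E^u$. Fix an adapted norm and a small $\vartheta>0$. For small $U$ and large $i$, the usual cone estimates hold at integer values of $s$:
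\begin{itemize}
\item the cone $|z^u|\geq\vartheta(|z^s|+|z^c|)$ is forward invariant, and solutions in it grow exponentially;
\item the cone $|z^s|\leq\vartheta(|z^c|+|z^u|)$ is forward invariant, and a solution decays exponentially as long as it stays outside this cone.
\end{itemize}
Assume $z\ne0$. Since $z$ grows at most linearly, it never enters the first cone. Let $k=\lfloor\sqrt{\vep_i}\,t_1\rfloor$. If $z(k)$ is outside the second cone, we obtain the first alternative of (R2), because $|z|\leq C|\Delta q|$ by \eqref{graph}. Otherwise $z(s)$ makes an angle $O(\vartheta)$ with $E^c$ for all $s\geq k$. Then $|\Delta x|\leq O(\vartheta)|z|\leq\frac12|\Delta q|$, which gives the second alternative. Reversed time is treated in the same way.

\textbf{Step 4: proof of (R3).} Suppose (R3) fails for a sequence of crossing orbits. Translate them so that they are outside $U_0\cup U_1$ at some time in $[0,1]$. By Step 2, the limit $x(s)$ joins the two lifts of $x_*$. The set of observable points is open. By (H2) there is thus an $s_1$ such that $x(s_1)$ projects to an observable point other than $x_*$. In particular $\mathsf I(s_1)\neq0$.

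Let $\ell$ be a line through this point as in \eqref{obs}. Choose $T$ such that \eqref{obs}, restricted to $|t|\le T$, has only the zero solution. By \eqref{av} there are times $t_i$ with $\sqrt{\vep_i}\,t_i\to s_1$ and $(y(t_i),t_i)\to(y_0,0)$ in $\T^2$. On $[t_i-T,t_i+T]$ the orbits converge to $\ell$, and $\dot p/\vep_i\to-\partial_qV(\ell)$. By \eqref{Psmall}, $\dist(p,P)\geq3\vep_i$ on this interval, so $\eta\wedge\dot p$ vanishes there.

Normalize the linearized solution by $|\xi(t_i)|+|\eta(t_i)|/\vep_i=1$. On the same interval,
$$\dot\xi=O(\vep_i),\qquad\dot\eta/\vep_i=-\partial_q^2H_1^i\,\xi+O(\vep_i).$$
In the limit we obtain a non-zero solution of \eqref{obs} for $|t|\leq T$, a contradiction.
\end{proof}

\subsection{Heteroclinic orbits with common endpoints}
From now on $c$ is a regular class of a fixed Hamiltonian. In this subsection and the next, constants may depend on all the data, including $\vep$. The following lemma converts a continuum of heteroclinic orbits into almost minimizers of a single problem of controlled duration.

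\begin{Lem}\label{anchor}
Suppose that $\cX(w)$ contains a continuum. Then there are a continuum $\cC\subset\cX(w)$, an integer $t_0$ and a constant $C_2$ such that the momentum of $\gamma_q$ is within $\vep$ of $P$ for $q\in\cC$ and $|t|\geq t_0$, and such that the following holds for a sequence of numbers $\delta\to0$. There are piecewise $C^1$ curves $\sigma_q$ in $\MM$, $q\in\cC$, such that:
\begin{enumerate}
\item they have the same endpoints, and integer durations at most $C_2/\delta$;
\item $A_c(\sigma_q)$ exceeds by at most $C_2\delta$ the infimum of $A_c$ over all curves with these endpoints and integer duration;
\item $\sigma_q$ contains an integer translate of $\gamma_q|_{[-t_0,t_0]}$, and elsewhere its momentum is within $2\vep$ of $P$.
\end{enumerate}
\end{Lem}
\begin{proof}
Each point of a continuum lies in arbitrarily small subcontinua. By Lemma \ref{cross} and Baire's theorem we can therefore choose $\cC$ and $t_0$ with the following property: all forward tails $\gamma_q|_{[t_0,\infty)}$ lie in one of $U_0,U_1$, all backward tails $\gamma_q|_{(-\infty,-t_0]}$ lie in the other, and the momenta of the tails are within $\vep$ of $P$.

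A \emph{$\delta$-chain} is a sequence of pieces of tails or of Aubry orbits, each between two distinct integer times, with total duration $O(1/\delta)$ and with jumps of size $O(\delta)$ between consecutive pieces. We claim that, after shrinking $\cC$, for a sequence $\delta\to0$ every point $\gamma_q(t_0)$ starts a $\delta$-chain whose last piece does not depend on $q$.

To prove the claim, shift time so that $t_0$ becomes $0$. Take $\cC$ small, and lift the tails continuously to one component of the preimage of $U\times\T$ in $\R^n$. Lift the Aubry orbits of the same sheet to this component in all possible ways. Speeds are bounded, so (R2) gives, for any two of these curves,
\begin{equation}\label{order}
d(t)\leq2|\Delta y(t)|+C(1+t)e^{-\kappa t}\qquad\text{whenever }|\Delta y(t)|\leq2.
\end{equation}
For two distinct Aubry orbits we may apply (R2) from an arbitrarily remote past. This gives $0<d\leq2|\Delta y|$ at all times. Thus the lifted Aubry set is a graph over a closed periodic set $Y\subset\R$, and the time-one map preserves the order of $Y$. Extend it affinely over the gaps to the lift $g$ of a circle homeomorphism. Let $\varrho$ be its rotation number.

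\emph{Case 1: $\varrho=a/b$ is rational.} At a large fixed time, place each tail between two Aubry orbits with $1\leq|\Delta y|\leq2$. The second alternative of (R2) holds for both pairs, so the tail stays between them. Hence the intervals
$$J_k=\{y_q(kb)-ka:\ q\in\cC\}$$
lie in a fixed bounded set. The curve $\gamma^\sharp_q(t)=\gamma_q(t+b)-(0,a)$ is also a lifted orbit of $I(w)$. Let $D$ be an upper bound for $|\gamma^\sharp_{q'}(0)-\gamma_q(0)|$, $q,q'\in\cC$.

Suppose first that $|\gamma_q^\sharp(kb)-\gamma_q(kb)|\leq C_1De^{-\kappa kb}$ for all $q$ and $k$. Fix $q_*\in\cC$, take any small $\delta$, and let $k=\lceil1/\delta\rceil$. Since $J_k$ is a bounded interval, \eqref{order} shows that $\gamma_q(kb)$ is joined to $\gamma_{q_*}(kb)$ by $O(1/\delta)$ points of the form $\gamma_{q'}(kb)$ with consecutive distances $O(\delta)$. In $\MM$, each of these points returns within $\delta$ of itself after time $b$. Follow $\gamma_q$ up to time $kb$, then follow each of these points for time $b$ and jump to the next. This is the required chain.

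Otherwise the opposite strict inequality holds for some $q_*$ and $k_0$. Shrink $\cC$ around $q_*$ so that
$$|\gamma^\sharp_{q'}(k_0b)-\gamma_q(k_0b)|>C_1De^{-\kappa k_0b}\qquad\text{for all }q,q'\in\cC.$$
By (R2), $y^\sharp_{q'}(t)-y_q(t)$ does not vanish for $t\geq k_0b$. By connectedness it has constant sign. So the intervals $J_k$, $k\geq k_0$, are disjoint, and the sum of their lengths is finite. For every small $\delta$, one of them with $1/\delta\leq k\leq2/\delta$ has length $O(\delta)$. By \eqref{order}, a single jump at time $kb$ takes each tail onto $\gamma_{q_*}$.

\emph{Case 2: $\varrho$ is irrational.} Let $\delta=1/b$, where $b$ is a large denominator of a convergent of $\varrho$. Any $b$ consecutive points of an orbit of the rotation meet every closed arc of length $2/b$. Among $\lfloor b/3\rfloor$ disjoint arcs of this length, choose one whose preimage $J$ under the Poincar\'e semiconjugacy has length $O(\delta)$. The endpoints of $J$ lie in the minimal set of $g$, and hence in $Y$. Let $z$ be the Aubry point over one of them.

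The number $y_q(b)$ lies in $Y$ or in a gap of $Y$. Let $[y^-,y^+]$ be this point, or the closure of this gap. The semiconjugacy is constant on it, so $g^k[y^-,y^+]\subset J$ modulo $1$ for some $0\le k\leq b$. Consider the Aubry orbits passing over $y^\pm$ at time $b$. If $y_q$ stays between them until time $b+k$, then \eqref{order} places $\gamma_q(b+k)$ within $O(\delta)$ of $z$. If not, $y_q$ meets one of them, and by \eqref{order} the two orbits are within $\delta$ at the next integer time. We then jump onto that Aubry orbit and follow it until time $b+k$. In both cases a last jump of size $O(\delta)$ reaches the orbit of $z$. Jumps which occur at the same time are merged. The claim is proved.

Apply the same argument to the backward tails, shrinking $\cC$ once more. The two sheets have the same rotation number, so the same sequence of $\delta$ works. For each $q$ we now have a chain of orbits of $I(w)$ which contains $\gamma_q|_{[-t_0,t_0]}$ and has endpoints $z^-,z^+$ independent of $q$.

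At a jump from $z$ to $z'$, replace the first unit of the next piece by $\gamma_{z'}(t)+(1-t)(z-z')$. This changes the momentum by $O(\delta)$. By the first variation formula and \eqref{sand}, the action of the new arc is
$$w(\phi z')-w(z)+O(\delta^2).$$
There are $O(1/\delta)$ jumps, so the resulting curve $\sigma_q$ has action $w(z^+)-w(z^-)+O(\delta)$. Every competing curve has action at least $w(z^+)-w(z^-)$.
\end{proof}

\subsection{Total disconnectedness}
\begin{Pro}\label{fans}
If $c$ is regular for $H$ and some $\cX(w)$ contains a continuum, then $H$ has $m$-fans for infinitely many $m$.
\end{Pro}
\begin{proof}
Take $\cC$ and $t_0$ from Lemma \ref{anchor}. Let $p_q(t)$ be the momentum of $\gamma_q$, and put
$$S=\{p_q(t):\ q\in\cC,\ |t|<t_0,\ \dist(p_q(t),P)>\tfrac52\vep\}.$$
We first show that some linear map $\Pi:\R^n\to\R^2$ sends $S$ onto a set containing a rectangle.

Fix $q_0\in\cC$. Choose subcontinua $\cC_i\ni q_0$ with diameters tending to zero, and points $q_i\in\cC_i\setminus\{q_0\}$. Along a subsequence, the normalized differences of the orbits of $q_i$ and $q_0$ converge to a non-zero solution $(\xi,\eta)$ of the linearized equations. Let $t_1$ be given by (R3), so that $|t_1|<t_0$. Put $e=\dot p_{q_0}(t_1)$, and choose a linear form $f$ with $f(e)=0$ and $f(\eta(t_1))=1$.

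For $q$ near $q_0$ and $r$ near $r_0=e\cdot p_{q_0}(t_1)$, the equation $e\cdot p_q(t)=r$ has a unique solution $t(q,r)$ near $t_1$. The function $\psi(q,r)=f(p_q(t(q,r)))$ is continuous. Since $f(e)=0$, the normalized differences $\psi(q_i,r_0)-\psi(q_0,r_0)$ tend to $1$. Fix a large $i$. By connectedness, $\psi(\cC_i,r)$ contains a fixed non-trivial interval for all $r$ near $r_0$. So $\Pi(p)=(e\cdot p,f(p))$ has the stated property.

Now take a small $\delta$ as in Lemma \ref{anchor}, and let $m$ be the largest integer with $\lambda_m^2>C_2\delta$. Then $C_2\delta\geq\lambda_{m+1}^2\geq\lambda_m^3$, so $C_2/\delta\leq\lambda_m^{-4}$. Any $N+1$ of the curves $\sigma_q$ therefore satisfy (1) and (2) of Definition \ref{fan}, with $\beta=\alpha(c)$.

We select them inductively, starting from an arbitrary one. The arcs $p_q([-t_0,t_0])$ have bounded length. So the $7\rho$-neighborhood of at most $N$ of them has an image under $\Pi$ of area $O(N\rho)=O(\rho^{1/2})$. For large $m$ it cannot contain $S$. Choose the next $q$ and a time $t$ so that $p_q(t)\in S$ lies outside the $7\rho$-neighborhood of the arcs already selected. Let $\rho j_i$ be the grid point nearest to $p_q(t)$. Then $j_i\in J_m$, and (3) holds because $\dot p_q$ is bounded. Property (4) holds for the central parts of the earlier curves by construction, and for their remaining parts by Lemma \ref{anchor}(3). Finally, $m\to\infty$ as $\delta\to0$.
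\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{main2}}
\begin{proof}[Proof of Theorem \ref{main}]
The space of triples $(H_0,H_1,c)$ is separable and metrizable in the $C^2\times C^2\times\R^n$ topology. So the triples with $c\in\Sigma(H_1)$ are covered by the interiors of countably many neighborhoods $\cU_j$ from Proposition \ref{regular}. Let $U^j$ and $K_j$ be the associated balls and numbers. We may assume that, for some $\nu_j>0$, we have $\partial_p^2H_0\geq3\nu_j$ and $\|\partial_p^2H_1\|\leq\nu_jK_j$ on $\cU_j$. We may also assume that $c$ ranges over a compact subset of $B_R$ on $\cU_j$.

Let $\mathcal B_{j,s}$ be the set of $H_0\in\cH$ for which there exist:
\begin{itemize}
\item $H_1\in\bG_s$, a class $c$ and $\vep\in[1/s,1/K_j]$ such that $(H_0,H_1,c)\in\cU_j$ and \eqref{nonres} holds with $K=K_j$;
\item a weak KAM solution $w$ on $\MM$, and a continuum in $I(w)$ of diameter at least $1/s$, each of whose orbits is outside $\pi^{-1}(U^j\times\T)$ at some time in $[0,1]$.
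\end{itemize}
This set is closed. Indeed, $\bG_s$ is compact in $C^2$, solutions and calibrated orbits pass to the limit by (M2), and a Hausdorff limit of compact connected sets is connected. It also has empty interior. By Propositions \ref{regular} and \ref{fans}, each of its elements admits $G=\vep H_1\in\bG$ with $\|\partial_p^2G\|\leq\nu_j$ and with $m$-fans for infinitely many $m$. By Proposition \ref{isolate}, each of its elements is a limit of Hamiltonians admitting no such $G$. Hence
$$\cR=\cH\setminus\bigcup_{j,s}\mathcal B_{j,s}$$
is residual.

Let $H_0\in\cR$ and $H_1\in\bG$. Take a locally finite cover of $\Sigma(H_1)$ by compact arcs, on each of which $(H_0,H_1,c)$ stays in a single $\cU_j$. In each arc mark the finitely many points where $l_1\omega+l_2=0$ for some $0<|l|\leq K_j$. Let $\cP$ be the set of marked points.

Let $\Gamma\subset\Sigma(H_1)\setminus\cP$ be a compact arc. For small $\vep$, every $c\in\Gamma$ satisfies \eqref{nonres} for its index $j$, and is therefore regular. Suppose that some $\cX(w)$ contained a continuum. By Lemma \ref{cross}, the orbits of a small subcontinuum would all be outside $\bar U_0\cup\bar U_1$ at a common time. Applying an iterate of $\phi$, we would get $H_0\in\mathcal B_{j,s}$ for large $s$. So Theorem \ref{force} applies at every point of $\Gamma$.

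By compactness, $c_1,\dots,c_k$ can be completed to a finite sequence of classes in $\Gamma$ such that Theorem \ref{force} applies to each consecutive pair. Start with $\cG(c_1,0)$ and apply the theorem successively. Choose a point in the last set obtained and follow its orbit backward. The orbit meets all the preceding sets in order. The set of class $c$ lies in $|p-c|\leq C\sqrt\vep$, and the segments in between stay within $C\sqrt\vep$ of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $x=x_*$ in \eqref{obs}, and regard $(y_0,\omega)$ as free parameters. By analyticity it suffices to impose \eqref{obs} for $t\in[0,1]$. The resulting Gram determinant is analytic in $\omega\in\R$. Since $\omega$ is bounded on $\Sigma$, it is enough to find one pair $(y_0,\omega)$ for which this determinant is not zero.

Since $F$ is analytic and not parallel to a fixed vector, $F\wedge dF\not\equiv0$. The Fourier support of $\partial_yF$ contains two independent vectors $(l_1,l_2)$, and both have $l_1\neq0$. For at least one of the two slopes $\omega=-l_2/l_1$ we have $F\wedge(\omega\partial_y+\partial_t)F\not\equiv0$. For all but finitely many $y_0$, the closed line $\ell$ of this slope then has two properties: $F|_\ell$ is not parallel to a fixed vector, and the mean $\bar F$ of $\partial_yF$ over $\ell$ is not zero.

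Consider first solutions of \eqref{obs} with $\xi=(0,\xi_y)$. Subtracting the equations at two times which differ by a period gives $\xi_y\bar F\wedge F|_\ell\equiv0$. So $\xi_y=0$, and then $\eta=0$. This restricted injectivity is an open condition, so it persists for a nearby irrational $\omega$.

For that $\omega$, let $(\xi,\eta)$ be any solution. Divide \eqref{obs} by $t$, and let $t\to\infty$ along times at which $\ell(t)$ approaches a given point of $\{x_*\}\times\T^2$. By unique ergodicity,
$$(Z''(x_*)\xi_x,0)\wedge F\equiv0.$$
Hence $\xi_x=0$ by (H1), and the restricted injectivity gives $(\xi,\eta)=0$.

The last assertion follows from Theorem \ref{main}. Cover $\Sigma$ by a locally finite family of compact arcs, and for each of them multiply $V$ by a Gevrey cut-off equal to $1$ near the arc. Take the union of the corresponding sets $\cP$, each restricted to its arc, and add the points where (H2) fails. This set is closed and countable. For small $\vep$, all the minimizers used above stay where the cut-off equals $1$, so the choice of cut-off plays no role.
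\end{proof}

\end{document}
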